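\documentclass[a4paper]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{ex}[lemma]{Example}

\begin{document}

\title[The relaxation time of mutation]{The relaxation time of mutation in
$m$-cluster categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that random mutation of cluster-tilting objects in the $m$-cluster
category of a Dynkin quiver with $n$ vertices has relaxation time at least a
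constant multiple of $n^{17/10}$. For $m=1$ and type $A$ this is the flip walk
on the triangulations of a polygon, and the result disproves the conjecture of
Aldous that its relaxation time has order $n^{3/2}$. The proof uses the
description of the objects by diagonals and a system of coalescing masses
placed on them. We also prove a polynomial upper bound in type $A$ for
every $m$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $Q$ be a Dynkin quiver with $n$ vertices and let $m\geq 1$. A basic
cluster-tilting object in the $m$-cluster category of $Q$ has $n$
indecomposable summands, and each of them can be exchanged in exactly $m$
ways~\cite{thomas,zhu}. If we choose the summand and its replacement at random,
we obtain a Markov chain which we call the \emph{mutation walk}. Its relaxation
time $\trel$, the inverse of its spectral gap, measures how well mutation
connects the cluster-tilting objects.

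In type $A$, Baur and Marsh~\cite{baurmarsh} described the $m$-cluster category
by diagonals of a polygon, extending the case $m=1$ treated in~\cite{ccs}.
The cluster-tilting objects become the dissections into $(m+2)$-gons, and
mutation becomes the flip of a diagonal. For $m=1$ the mutation walk is thus
the flip walk on triangulations, or simple random walk on the associahedron.
This walk was considered by Aldous~\cite{aldous1}, who conjectured that its
relaxation time has order $n^{3/2}$; see~\cite{aldous2}.

Our main result (Theorem~\ref{thm:main}) is that for every $m$ there is a
constant $c>0$ such that, in every Dynkin type,
$$\trel\geq c\,n^{17/10}.$$
In particular Aldous' conjecture is false, and it remains false if a factor
$n^{o(1)}$ is allowed. The bound holds for the generalised cluster complexes of
Fomin and Reading~\cite{fominreading} of all irreducible root systems.

The lower bound of order $n^{3/2}$ for triangulations is due to Molloy, Reed
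and Steiger~\cite{mrs}. In the other direction, McShine and
Tetali~\cite{mcshinetetali} proved that $\trel=O(n^4)$. Up to logarithmic
factors, Eppstein and Frishberg~\cite{ef} lowered this to $n^3$, and Alev,
Frishberg, Sarantis and Tetali~\cite{afst} have announced $n^2$.
Upper bounds in types $B$ and $D$, for $m=1$, are given in~\cite{cdf}.
It is also shown in~\cite{ef} that the edge expansion of the associahedron
is $n^{-1/2}$ up to a logarithmic factor. So the slow relaxation found here
cannot be detected by cutting the graph into two parts.

Instead we construct a real-valued function which varies very little under
mutation. The diagonals of a dissection joining two fixed arcs of the polygon
are nested, and when there are any, there are typically about $\sqrt n$ of
them. Counting them gives the bound $n^{3/2}$. We give each of these diagonals
a mass and let neighbours coalesce, scale by scale. Between coalescences the
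masses decay, large masses at a higher rate than small ones. This damps the
effect of removing one diagonal by an additional constant factor on each of
about $\log n$ scales, which accounts for the gain of a power of $n$.
Masses which add at mergers and follow a differential equation in between
have been studied in connection with nested
coalescents~\cite{lambertschertzer}; we need no results from that theory.

We further show that $\trel=O(n^4)$ in type $A$ for every $m$, by adapting the
comparison in~\cite{mcshinetetali} and a coupling of Wilson~\cite{wilson}.
For $m\geq 2$ the bound in~\cite{ef} is quasi-polynomial. We do not determine
the exact order of $\trel$.

\section{Notation and Definitions}\label{se:notation}

We fix $m\geq 1$. The letters $c,C$ denote positive constants which depend only
on $m$ and may change from line to line, and $x\asymp y$ means that
$cy\leq x\leq Cy$.

Let $\Phi$ be an irreducible root system of rank $n$ and let
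$\triangle=\triangle^m(\Phi)$ be its generalised cluster
complex~\cite{fominreading}. Each facet of $\triangle$ has $n$ vertices, and
each face with $n-1$ vertices lies in exactly $m+1$ facets. If $\Phi$ is
simply-laced, the vertices correspond to the indecomposable objects of the
$m$-cluster category and the facets to its basic cluster-tilting
objects~\cite{thomas,zhu}.

\begin{definition}
Let $T$ be a uniformly distributed facet. Remove a uniformly chosen vertex from
$T$, and let $T'$ be chosen uniformly from the $m$ other facets containing the
remaining face. For a real function $f$ on the facets, put
$$\cE(f)=\tfrac12\,\E\big(f(T)-f(T')\big)^2,\qquad \Var f=\Var f(T).$$
The \emph{relaxation time} $\trel$ is the least number such that
$\Var f\leq \trel\,\cE(f)$ for all $f$.
\end{definition}

Thus $\trel=(1-\lambda)^{-1}$, where $\lambda$ is the second largest eigenvalue
of the mutation walk. In particular $\trel\geq 1/2$.

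\begin{lemma}\label{lm:removal}
If $f$ is defined on all faces of $\triangle$, then
$$\cE(f)\leq \frac2n\,\E\sum_{d\in T}\big(f(T)-f(T\setminus\{d\})\big)^2.$$
\end{lemma}

\begin{proof}
The differences $f(T)-f(T\cap T')$ and $f(T')-f(T\cap T')$ have the same law.
Hence $\cE(f)\leq 2\,\E(f(T)-f(T\cap T'))^2$.
\end{proof}

We recall the polygon models for the classical
types~\cite[Section 5]{fominreading}; see also~\cite{tzanaki}.
(Types $B$ and $C$ give the same complex.) Put $N=n+1$ in type $A_n$, and $N=n$
in types $B_n$ and $D_n$. Let $\Pi$ be a regular polygon with
$$mN+2,\qquad 2mN+2,\qquad 2m(N-1)+2$$
vertices in types $A$, $B$, $D$ respectively, numbered cyclically by integers.
Until the end of Section~\ref{se:proof} we assume that $N$ is large.

For $1\leq k\leq N/2$, we say that the diagonal joining $x$ and $x+mk+1$ has
\emph{size} $k$. Its \emph{inside} is the polygon with vertices
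$x,x+1,\ldots,x+mk+1$. In types $B$ and $D$ such a diagonal stands for the pair
formed by itself and its image under the half-turn. By a \emph{dissection} we
always mean a dissection into $(m+2)$-gons, which we call \emph{cells}.
We use the following properties of the models.
\begin{itemize}
\item A diagonal $d$ of size $k$ is a vertex of $\triangle$, and two crossing
diagonals do not lie in a common face.
\item The facets containing $d$ are the unions of $\{d\}$, a dissection of the
inside of $d$, and a facet of a complex isomorphic to the one of the same type
with $N-k$ in place of $N$. The last two can be chosen independently.
\item The number $V_N$ of facets in types $A$, $B$, $D$ is respectively
$$F_N=\frac{1}{mN+1}\binom{(m+1)N}{N},\qquad \binom{(m+1)N}{N},$$
$$\frac{(2m+1)N-2m}{N}\binom{(m+1)(N-1)}{N-1}.$$
\end{itemize}
Here $F_k$ is the number of dissections of an $(mk+2)$-gon, and $F_0=1$. Put
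$$\rho=\frac{m^m}{(m+1)^{m+1}},\qquad w(k)=\rho^kF_k,\qquad v(k)=\rho^kV_k.$$
The formulas give $w(k+1)/w(k)=1-\frac{3}{2k}+O(k^{-2})$. The same holds for
$v$, with $\frac12$ in place of $\frac32$ in types $B$ and $D$. Hence $w(k)$
and $v(k)$ are decreasing for large $k$, and
\begin{equation}\label{eq:asymptotics}
w(k)\asymp k^{-3/2}\quad(k\geq 1),\qquad
v(k)\asymp v(N)\quad (N/2\leq k\leq N).
\end{equation}
Decomposing a dissection at the cell on a fixed boundary edge shows that
$y=\sum_{k\geq0}w(k)$ satisfies $y=1+\rho y^{m+1}$. The only positive solution
is $y=(m+1)/m$.

\section{A chain of nested diagonals}\label{se:chain}

In this section we compare the diagonals of $T$ joining two fixed arcs with a
random walk. Let $a=6\lfloor N/100\rfloor$ and
$$\cS=\{(i,j)\in\Z^2\,:\,a\leq i,j\leq 2a,\ i+j\equiv 1\ (\mathrm{mod}\ m)\}.$$
We identify $d=(i,j)\in\cS$ with the diagonal joining the vertices $-i$ and
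$j$. Its size $k(d)=(i+j-1)/m$ lies between $cN$ and $N/4$. Distinct elements
of $\cS$ are distinct vertices of $\triangle$, and $|\cS|\asymp N^2$.

We give $\Z^2$ the product order. Incomparable elements of $\cS$ cross, so
$T\cap\cS$ is a chain. By a \emph{segment} of a chain we mean a non-empty set
of consecutive elements.

\begin{definition}
Let $u$ be uniform on $\{0,\ldots,m\}$ and let $k_1,\ldots,k_m$ have the law
$\frac{m}{m+1}w$, all independently. Let $q$ be the law of the \emph{step}
$$\xi=\Big(\sum_{l\leq u}(mk_l+1),\ \sum_{l>u}(mk_l+1)\Big)\in\Z^2.$$
For $d\in\cS$, let $R_d=\{d_r:r\in\Z\}$ be the chain with $d_0=d$ whose
increments $d_{r+1}-d_r$ are independent with law $q$.
\end{definition}

We write $|\xi|$ for the sum of the coordinates of $\xi$. It is a positive
multiple of $m$, so $R_d\cap\cS=R_d\cap[a,2a]^2$. By~\eqref{eq:asymptotics},
for $r\geq 1$,
\begin{equation}\label{eq:tail}
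\PP(|\xi|>r)\asymp r^{-1/2},\qquad \E\min(|\xi|,r)\leq Cr^{1/2}.
\end{equation}

\begin{ex}
For $m=1$ the $F_k$ are the Catalan numbers, and each of the steps $(k+1,0)$
and $(0,k+1)$ has probability $F_k/4^{k+1}$. Two consecutive diagonals are
sides of a triangle, and $k$ is the number of triangles behind its third side.
\end{ex}

\begin{prop}\label{prop:comparison}
Let $P\subseteq\cS$ be a chain and let $d\in P$. Then
\begin{enumerate}
\item $\PP(P\text{ is a segment of }T\cap\cS)\geq
cN^{-3/2}\,\PP(P\text{ is a segment of }R_d)$;
\item $\PP(T\cap\cS=P)\leq CN^{-3/2}\,\PP(R_d\cap\cS=P)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $e<e'$ belong to $T\cap\cS$. Any diagonal of $T$ separating them lies in
$\cS$. So they are consecutive if and only if they are sides of a common cell.
Such a cell has $m$ further sides. For some $u$, there are $u$ of them along
the first arc and $m-u$ along the second. Behind the $l$th side lies a
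dissected polygon with $k_l\geq0$ cells, which takes up $mk_l+1$ boundary edges
of $\Pi$. In the definition of $q$, the tuple $(u,k_1,\ldots,k_m)$ has
probability $\rho\prod_l w(k_l)$. It follows that there are
$\rho^{k(e)-k(e')}q(e'-e)$ ways of dissecting the region between $e$ and $e'$
so that these two diagonals are consecutive.

Write $P=\{e_1<\cdots<e_L\}$ and $q(P)=\prod_{r<L}q(e_{r+1}-e_r)$. Counting
also the choices inside $e_1$ and outside $e_L$, we obtain
\begin{equation}\label{eq:segment}
\PP(P\text{ is a segment of }T\cap\cS)
=q(P)\,\frac{w(k(e_1))\,v(N-k(e_L))}{v(N)}.
\end{equation}
The fraction is $\asymp N^{-3/2}$ by~\eqref{eq:asymptotics}, and $q(P)$ is the
probability that $P$ is a segment of $R_d$. This proves (1).

We have $T\cap\cS=P$ exactly when $P$ is a segment which cannot be extended at
either end. By~\eqref{eq:segment} and inclusion--exclusion, this has
probability $q(P)\alpha\beta/v(N)$, where
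\begin{align*}
\alpha&=w(k(e_1))-\sum_{e\in\cS,\ e<e_1}q(e_1-e)\,w(k(e)),\\
\beta&=v(N-k(e_L))-\sum_{e\in\cS,\ e>e_L}q(e-e_L)\,v(N-k(e)).
\end{align*}
Both numbers are non-negative, again by~\eqref{eq:segment}. Since $w$ and $v$
are decreasing in the range concerned,
$$\alpha\leq w(k(e_1))\,\PP(e_1-\xi\notin\cS),\qquad
\beta\leq v(N-k(e_L))\,\PP(e_L+\xi\notin\cS).$$
Once the chain $R_d$ has left $\cS$ it does not return, so
$$\PP(R_d\cap\cS=P)=q(P)\,\PP(e_1-\xi\notin\cS)\,\PP(e_L+\xi\notin\cS).$$
This proves (2).
\end{proof}

\begin{lemma}\label{lm:empty}
We have $\PP(T\cap\cS=\emptyset)\geq c$.
\end{lemma}

\begin{proof}
Proposition~\ref{prop:comparison}(1), applied to one-element chains, gives
$\E|T\cap\cS|\geq cN^{1/2}$. A step with $|\xi|>2a$ leaves $\cS$, so
$\E|R_d\cap\cS|\leq CN^{1/2}$ by~\eqref{eq:tail}. Hence
Proposition~\ref{prop:comparison}(2) gives
$$\E|T\cap\cS|^2\leq CN^{-3/2}\sum_{d\in\cS}\E|R_d\cap\cS|\leq CN.$$
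By the Cauchy--Schwarz inequality, $\PP(T\cap\cS\neq\emptyset)\geq c$.

The same argument applies to the set $\cS'$ obtained by rotating $\cS$ through
$3a/2$ vertices. A diagonal in $\cS'$ has one end in $[-a/2,a/2]$ and the other
in $[5a/2,7a/2]$, so it crosses every diagonal in $\cS$. Thus
$T\cap\cS'\neq\emptyset$ implies $T\cap\cS=\emptyset$.
\end{proof}

\section{Coalescing masses}\label{se:masses}

This section does not involve the polygon. For $x\geq0$ put
$$b(x)=\frac x2+\frac{x^2}{6},\qquad \nu(x)=xe^{-x}.$$
We regard $\nu$ as a probability law; it has mean $2$ and second moment $6$.
Its convolution square is $(\nu*\nu)(x)=x^3e^{-x}/6$, and we have
\begin{equation}\label{eq:stationary}
(b\nu)'=\nu-\nu*\nu.
\end{equation}

\begin{definition}
(1) A \emph{labelled chain} is a chain indexed by an interval of $\Z$, with a
\emph{mass} $x_r\geq0$ on each element and a positive \emph{height} on each gap
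between consecutive elements.

(2) Its \emph{blocks at time $t$} are the segments obtained by cutting all gaps
of height greater than $t$. We assume that they are finite. At time $0$ the
blocks are the single elements, with their given masses. As $t$ increases, the
mass of each block obeys the equation $\dot x=-b(x)$, and when blocks merge
their masses are added.

(3) A random labelled chain is \emph{standard} if its masses and heights are
independent, the masses have law $\nu$, and the heights are exponential with
mean $1$.
\end{definition}

Note that the mass of a block at time $t$ depends only on $t$ and on the masses
and heights within that block.

\begin{lemma}\label{lm:stationary}
In a standard chain indexed by $0,1,2,\ldots$, the mass of the first block has
law $\nu$ at every time. This block absorbs its neighbour at the times of a
Poisson process of rate $1$. The absorbed masses have law $\nu$ and are
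independent of each other, of these times and of $x_0$.
\end{lemma}

\begin{proof}
Let $\mu_t$ be the law of the mass of the first block at time $t$. This block
ends at the first gap of height $h>t$. The excess $h-t$ is exponential with
mean $1$ and independent of the contents of the block, and the chain beyond
this gap is a new, independent standard chain. The next absorption occurs at
time $h$, and the block absorbed is the first block of the new chain at that
time. Repeating this argument, we see that the absorption times
$s_1<s_2<\cdots$ form a Poisson process of rate $1$. Given these times and
$x_0$, the absorbed masses are independent with laws
$\mu_{s_1},\mu_{s_2},\ldots$. It remains to show that $\mu_t=\nu$.

Let $\varphi_t$ be the flow of $\dot x=-b(x)$, acting on laws by push-forward.
Conditioning on the last absorption before time $t$ gives
\begin{equation}\label{eq:renewal}
\mu_t=e^{-t}\varphi_t(\nu)
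+\int_0^te^{-(t-s)}\varphi_{t-s}(\mu_s*\mu_s)\,ds.
\end{equation}
On the other hand, \eqref{eq:stationary} and an integration by parts show that,
when tested against smooth functions,
$$\frac{d}{ds}\big(e^{-s}\varphi_s(\nu)\big)=-e^{-s}\varphi_s(\nu*\nu).$$
So the constant family $\nu$ also satisfies~\eqref{eq:renewal}. Subtracting, we
find $\|\mu_t-\nu\|\leq 2\int_0^t\|\mu_s-\nu\|\,ds$ in the total variation
norm. By Gronwall's lemma, $\mu_t=\nu$.
\end{proof}

The next statement is the source of the exponent in our main result.

\begin{prop}\label{prop:influence}
In a standard chain indexed by $\Z$, let $D_t$ be the amount by which the mass
at time $t$ of the block containing $0$ decreases if $x_0$ is replaced by $0$.
Then
$$\E D_t^2\leq Ce^{-12t/5}.$$
\end{prop}

\begin{proof}
Let $X_t$ and $Y_t$ be the masses of this block before and after the
replacement, so that $D_t=X_t-Y_t\geq0$. At a merger, $X_t$ and $Y_t$ increase
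by the same amount. Between mergers,
$$\dot D_t=-\Big(\frac12+\frac{X_t+Y_t}{6}\Big)D_t
\leq-\Big(\frac12+\frac{Y_t}{3}\Big)D_t.$$
We apply Lemma~\ref{lm:stationary} on both sides of $0$. It shows that $Y$ is
independent of $x_0$ and is a Markov process, which follows $\dot y=-b(y)$ and,
at rate $2$, jumps upwards by independent amounts of law $\nu$. Write $\E_x$
for the expectation when this process starts at $x$, and put
$$u(t,x)=\E_x\exp\Big(-\int_0^t\big(1+\tfrac23Y_s\big)\,ds\Big).$$
Then $\E D_t^2\leq 6\,u(t,0)$.

For fixed jump times and jump sizes we have
$0\leq\partial Y_s/\partial x\leq e^{-s/2}$. So $u$, which takes values in
$[0,1]$, has a bounded continuous derivative in $x$. It satisfies the backward
equation
\begin{equation}\label{eq:backward}
\partial_tu=-b\,\partial_xu-\Big(3+\frac{2x}{3}\Big)u
+2\int_0^\infty u(t,x+z)\,\nu(z)\,dz.
\end{equation}
We integrate this against
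$$g(x)=\Big(1+\frac{5x}{2}+\frac{5x^2}{6}\Big)e^{-x}.$$
Direct calculation gives
\begin{align*}
e^x\,b\,g'&=\tfrac34x-\tfrac16x^2-\tfrac59x^3-\tfrac5{36}x^4,\\
e^x\big(b'-3-\tfrac23x+\tfrac{12}5\big)g
&=-\tfrac1{10}-\tfrac7{12}x-\tfrac{11}{12}x^2-\tfrac5{18}x^3,\\
2e^x(\nu*g)&=x^2+\tfrac56x^3+\tfrac5{36}x^4.
\end{align*}
The sum of the right hand sides is $-\frac1{12}(x-1)^2-\frac1{60}$, which is
negative. Therefore
$$(bg)'-\Big(3+\frac{2x}3\Big)g+2\,\nu*g\leq-\frac{12}5\,g.$$
Let $I(t)=\int_0^\infty u(t,x)g(x)\,dx$. We use~\eqref{eq:backward} and
integrate by parts; there are no boundary terms, since $b(0)=0$ and $g$ decays
exponentially. This gives $I'\leq-\frac{12}5I$, so $I(t)\leq Ce^{-12t/5}$.

Finally, $\nu\leq g$, so at $x=0$ equation~\eqref{eq:backward} gives
$$\partial_tu(t,0)\leq-3u(t,0)+2I(t).$$
As $3>12/5$, it follows that $u(t,0)\leq Ce^{-12t/5}$.
\end{proof}

\section{Proof of the lower bound}\label{se:proof}

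Our aim is now to turn the chains of Section~\ref{se:chain} into labelled
chains. The labels must be standard on $R_d$, and must behave well when a
diagonal is removed. We achieve both by attaching the heights to the boundary
edges of the polygon.

\subsection{The test function}

Take two copies of $\Z$, one for each coordinate of $\Z^2$. An \emph{edge} is
an interval $[i,i+1]$ in one of these copies. The function
$G(s)=\E\,s^{|\xi|}$ is an increasing homeomorphism of $[0,1]$. To each edge we
attach a uniform random variable $U\in(0,1)$, and we call $-\log(1-G(U))$ the
height of the edge. To each point of $\Z^2$ we attach a mass with law $\nu$.
All these variables are independent of each other, of $T$ and of the chains
$R_d$. We denote their collection by $\omega$, and the expectation over it by
$\E_\omega$.

For $d=(i,j)<d'=(i',j')$, let $h(d,d')$ be the greatest height of an edge lying
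in $[i,i']$ in the first copy or in $[j,j']$ in the second. With these masses
and heights, chains in $\Z^2$ become labelled chains.

\begin{lemma}\label{lm:labels}
(1) When $R_d$ and $\omega$ are both random, $R_d$ is a standard chain.

(2) Removing an element from a chain has the same effect on the masses of the
blocks as replacing its mass by $0$. (An empty block has mass $0$.)
\end{lemma}

\begin{proof}
(1) Different gaps of $R_d$ involve disjoint sets of edges, so their heights
are independent. A gap given by a step $\xi$ involves $|\xi|$ edges. The
maximum $U^*$ of their variables therefore has distribution function $G$.
So $G(U^*)$ is uniform and the height of the gap is exponential with mean $1$.
The assertion about the masses is clear.

(2) For $d<d'<d''$ we have $h(d,d'')=\max(h(d,d'),h(d',d''))$. Hence the time
at which two elements come to lie in one block does not depend on the other
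elements of the chain. Since $b(0)=0$, a block of mass $0$ keeps this mass
until it merges, and then contributes nothing.
\end{proof}

Fix a time $\theta>0$, and call an edge \emph{high} if its height exceeds
$\theta$. The high edges cut each copy of $\Z$ into intervals. A product of two
such intervals, one from each copy, is a \emph{box}. The blocks of a chain at
time $\theta$ are its non-empty intersections with the boxes.

\begin{definition}
For a chain $P\subseteq\cS$, let $f_\omega(P)$ be the sum of the masses at time
$\theta$ of those blocks of $P$ whose box is contained in $[a,2a]^2$.
For a face $A$ of $\triangle$, put $f_\omega(A)=f_\omega(A\cap\cS)$.
\end{definition}

\subsection{Its energy and its mean}

\begin{lemma}\label{lm:energy}
We have $\E_\omega\,\cE(f_\omega)\leq CN^{-1/2}e^{-12\theta/5}$.
\end{lemma}

\begin{proof}
For $d\in P$ write $\nabla_d(P)=f_\omega(P)-f_\omega(P\setminus\{d\})$.
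Lemma~\ref{lm:removal} and Proposition~\ref{prop:comparison}(2) give, for
fixed $\omega$,
$$\cE(f_\omega)\leq CN^{-5/2}\sum_{d\in\cS}\E\,\nabla_d(R_d\cap\cS)^2.$$
If the box of $d$ is not contained in $[a,2a]^2$, then
$\nabla_d(R_d\cap\cS)=0$. Otherwise $d$ has the same block in $R_d\cap\cS$ as
in $R_d$. In that case, by Lemma~\ref{lm:labels}(2), $\nabla_d(R_d\cap\cS)$ is
the quantity $D_\theta$ of Proposition~\ref{prop:influence} for the chain
$R_d$. We now average over $\omega$ and use Lemma~\ref{lm:labels}(1),
Proposition~\ref{prop:influence} and $|\cS|\leq CN^2$.
\end{proof}

\begin{lemma}\label{lm:mean}
There is an $\varepsilon>0$, depending only on $m$, such that if
$e^\theta=\varepsilon N^{1/2}$ and $N$ is large, then
$\E_\omega\E f_\omega(T)\geq c$.
\end{lemma}

\begin{proof}
Let $e^\theta=\varepsilon N^{1/2}$ with $\varepsilon<1$. The constants below do
not depend on $\varepsilon$. Let $\cS_0=\cS\cap[4a/3,5a/3]^2$. For
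$d\in\cS_0$ and a chain $P$ containing $d$, consider the following conditions,
where blocks are taken at time $\theta$.
\begin{itemize}
\item[(i)] The element $d$ has a predecessor $d^-$ in $P$, and
$h(d^-,d)>\theta$.
\item[(ii)] $|d-d^-|\leq a/6$.
\item[(iii)] There is a first element $d^+$ of $P$ after the block of $d$, and
$|d^+-d|\leq a/6$.
\item[(iv)] In both copies of $\Z$, each of the intervals $[a,7a/6]$ and
$[11a/6,2a]$ contains a high edge.
\end{itemize}
Let $Z_d(P)$ be the mass of the block of $d$ if $d\in P$ and all four
conditions hold, and let it be $0$ otherwise. By (i), $d$ is the first element
of its block, and by (iv) its box lies in $[a,2a]^2$. Hence
$$f_\omega(T)\geq\sum_{d\in\cS_0}Z_d(T\cap\cS).$$
For fixed $\omega$, the conditions and the value of $Z_d(P)$ are determined by
the segment from $d^-$ to $d^+$, which lies in $\cS$. Summing
Proposition~\ref{prop:comparison}(1) over the possible segments, we obtain
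\begin{equation}\label{eq:mean}
\E_\omega\E f_\omega(T)\geq cN^{-3/2}\sum_{d\in\cS_0}\E_\omega\E Z_d(R_d).
\end{equation}

Now let $P=R_d$, with $\omega$ random. Condition (i) has probability
$e^{-\theta}$. It is independent of the steps, heights and masses from $d$
onwards. So, given (i), the mass of the block of $d$ has law $\nu$ by
Lemma~\ref{lm:stationary}. We estimate the probabilities, given (i), that the
other conditions fail.

By~\eqref{eq:tail}, (ii) fails with conditional probability at most
$CN^{-1/2}e^\theta=C\varepsilon$.

The number of steps from $d$ to $d^+$ has mean $e^\theta$, and it is a stopping
time for the independent pairs consisting of a step and its height. We truncate
the steps at $a$ and apply Wald's identity and Markov's inequality. This shows
that (iii) fails with probability at most
$6a^{-1}e^\theta\,\E\min(|\xi|,a)\leq C\varepsilon$.

Let $\delta$ be the probability that a given edge is high. Then
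$$e^{-\theta}=1-G(1-\delta)\leq\E\min(1,\delta|\xi|)\leq C\delta^{1/2},$$
so (iv) fails with probability at most
$4(1-\delta)^{a/6}\leq 24/(\delta a)\leq C\varepsilon^2$. The event that both
(i) and (ii) hold involves only edges in $[7a/6,11a/6]$, so it is independent
of (iv).

Thus, given (i), all four conditions hold with probability at least
$1-C\varepsilon$. By the Cauchy--Schwarz inequality,
$$\E_\omega\E Z_d(R_d)\geq e^{-\theta}\big(2-\sqrt{6C\varepsilon}\big),$$
which is at least $e^{-\theta}\geq N^{-1/2}$ if $\varepsilon$ is small enough.
Since $|\cS_0|\geq cN^2$, the lemma follows from~\eqref{eq:mean}.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{thm:main}
For every $m\geq1$ there is a constant $c>0$ with the following property. For
every irreducible root system $\Phi$ of rank $n$, the mutation walk on
$\triangle^m(\Phi)$ satisfies
$$\trel\geq c\,n^{17/10}.$$
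In particular, this holds for mutation of cluster-tilting objects in the
$m$-cluster category of any Dynkin quiver with $n$ vertices.
\end{theorem}

\begin{proof}
Since $\trel\geq1/2$, we may assume that $n$ is large, and hence that $\Phi$ is
of classical type. Choose $\theta$ as in Lemma~\ref{lm:mean}.
Lemma~\ref{lm:energy} gives
$$\E_\omega\,\cE(f_\omega)\leq CN^{-1/2-6/5}=CN^{-17/10}.$$
We have $f_\omega(T)=0$ whenever $T\cap\cS=\emptyset$. So
$\Var f_\omega\geq c\,(\E f_\omega(T))^2$ by Lemma~\ref{lm:empty}.
Jensen's inequality and Lemma~\ref{lm:mean} now give
$\E_\omega\Var f_\omega\geq c$. The theorem follows on averaging the inequality
$\Var f_\omega\leq\trel\,\cE(f_\omega)$ over $\omega$.
\end{proof}

\begin{cor}
The flip walk on the triangulations of a convex $(n+3)$-gon has relaxation time
at least $cn^{17/10}$, so Aldous' conjecture does not hold. For large $n$, the
same lower bound holds for its total variation mixing time.
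\end{cor}

\begin{proof}
Take $m=1$ and $\Phi$ of type $A_n$. For the second statement, recall that the
mixing time is at least $(\trel-1)\log2$; see~\cite[Theorem 12.5]{levinperes}.
\end{proof}

\section{An upper bound in type $A$}

In this section $\Phi$ is of type $A_n$ and $N=n+1$. We compare mutation with a
chain on lattice paths, as was done for $m=1$ in~\cite{mcshinetetali}.

After choosing a boundary edge as root, we may regard a dissection of $\Pi$ as
a plane tree with $N$ nodes, each having $m+1$ children which are nodes or
leaves. We write $(A_1,\ldots,A_{m+1})$ for a node with the given subtrees.
A diagonal corresponds to a pair of adjacent nodes. Together these carry $2m+1$
subtrees, and a mutation changes the choice of the $m+1$ consecutive ones which
are attached to the lower node.

List the nodes and leaves in depth-first order, omitting the last leaf, and
record $+1$ for a node and $-1$ for a leaf. The partial sums form a path
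$p(0),\ldots,p(M)$, where $M=(m+1)N$. Let $p_0$ be the path in which one step
$+1$ followed by $m$ steps $-1$ is repeated $N$ times. The trees correspond
bijectively to the paths $p\geq p_0$ having the same endpoints as $p_0$.

The \emph{path chain} chooses $i\in\{1,\ldots,M-1\}$ uniformly and tosses a
fair coin. According to the outcome, it replaces $p(i)$ by the largest or the
smallest value which gives such a path. This chain is symmetric. Let $\cE'$ be
defined for it in the same way as $\cE$. The following argument is
Wilson's~\cite{wilson}.

\begin{lemma}\label{lm:wilson}
For every function $f$ we have $\Var f\leq CN^3\cE'(f)$.
\end{lemma}

\begin{proof}
Run two paths $p\geq p'$ with the same sites and coins; their order is
preserved. If site $i$ is chosen, the expected new value of $p(i)$ is
$\frac12(p(i-1)+p(i+1))$, unless $p$ has a local maximum at $i$ and
$p(i)=p_0(i)$. In this exceptional case it is larger by $1$. If the exceptional
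case occurs for $p$, then it occurs for $p'$. Hence the expected new value of
$(p-p')(i)$ is at most the average of $(p-p')(i-1)$ and $(p-p')(i+1)$.

It follows that each step multiplies the expectation of
$\sum_i(p-p')(i)\sin(\pi i/M)$ by at most $1-\gamma$, where
$\gamma=(1-\cos(\pi/M))/(M-1)$. Starting from the highest and the lowest path,
we see that after $t$ steps all paths have met, except with probability
$O((1-\gamma)^t)$ as $t\to\infty$. So the spectral gap is at least
$\gamma\geq cN^{-3}$.
\end{proof}

\begin{theorem}
In type $A_n$ we have $cn^{17/10}\leq\trel\leq Cn^4$ for every $m$.
\end{theorem}

\begin{proof}
Up to reversal, a move of the path chain interchanges a leaf $\ell$ with a node
$z=(A_1,\ldots,A_{m+1})$ following it in the list. Then $\ell$ is the last leaf
of the sibling $B$ immediately to the left of $z$. The move replaces $\ell$ by
$(\ell,A_1,\ldots,A_m)$ and $z$ by $A_{m+1}$.

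We realise it by mutations. The first replaces the siblings $B,z$ by
$(B,A_1,\ldots,A_m)$ and $A_{m+1}$. If $B=\ell$ we have finished. If
$B=(B_1,\ldots,B_m,B')$, the next mutation is
$$(B,A_1,\ldots,A_m)\ \longmapsto\
\big(B_1,\ldots,B_m,(B',A_1,\ldots,A_m)\big),$$
and we continue with $B'$ in place of $B$. This takes at most $N$ mutations.

Any one of these mutations, taken with its direction, determines the lower node
which it creates. It therefore determines the rest of the sequence, and so the
move. Thus each edge of the mutation graph is used for at most two moves. By
the Cauchy--Schwarz inequality,
$$\cE'(f)\leq 2N\cdot\frac{mn}{2(M-1)}\,\cE(f)\leq N\cE(f).$$
The upper bound now follows from Lemma~\ref{lm:wilson}, and the lower bound is
Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}
Equation~\eqref{eq:stationary} also holds for $b(x)=x$ and $\nu(x)=e^{-x}$.
With this choice $D_t=x_0e^{-t}$, the test function is a weighted count of
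diagonals, and Section~\ref{se:proof} gives the bound $n^{3/2}$ of~\cite{mrs}.
The improvement is thus due entirely to the quadratic term in $b$. We have not
optimised the choice of $b$, and we do not expect $17/10$ to be the true
exponent. It would be interesting to know whether $\log\trel/\log n$ converges,
and whether its limit is independent of $m$ and of the type.
\end{remark}

\end{document}
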